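\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm}
\usepackage{hyperref}
\usepackage[top=1in, bottom=1.25in, left=1.10in, right=1.10in]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Mp}{\mathbb{M}_+}
\newcommand{\Id}{\mathbb{I}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bfeta}{\bm{\eta}}
\newcommand{\bfzeta}{\bm{\zeta}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dt}{\,\mathrm{d}t}
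\newcommand{\ds}{\,\mathrm{d}s}
\newcommand{\dr}{\,\mathrm{d}r}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title{Fractional transport noise prevents interpenetration in nonlinear elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{74B20; 35L72; 35R60; 60H50; 60G22}
\keywords{Nonlinear elastodynamics, transport noise, non-interpenetration, regularisation by noise}

\begin{abstract}
We study the motion of a periodic hyperelastic body in $d$ dimensions whose stored energy blows up like $(\det F)^{-q}$ under compression. For large data, global well-posedness in a class of injective deformations is an open problem. We prove that it holds almost surely for $q>d/2$, once the velocity is subject to an energy-conserving fractional Brownian transport noise of small Hurst index and arbitrarily small amplitude. Smooth data give smooth solutions, uniqueness holds among all distributional solutions, and no convexity of the energy is needed. The exponent $d/2$ cannot be lowered.
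\end{abstract}

\maketitle

\section{Introduction}
We study an elastic body of unit density which fills $\R^d$, the case of main interest being $d=3$. Its deformation is $\by(t,x)=x+\bfeta(t,x)$, where the displacement $\bfeta$ is periodic in space and solves the quasilinear system
\begin{align}\label{eq:det}
\partial_t^2\bfeta=\Div S(F),\qquad F=\Id+\nabla\bfeta,\qquad S=DW.
\end{align}
Here $W$ is the stored energy and $S$ is the Piola--Kirchhoff stress. A realistic energy is only defined for $\det F>0$, and it tends to infinity as $\det F\to0$. The reader may keep two classes of materials in mind.
\begin{itemize}
\item \textbf{Compressible solids.} With $a_1,a_2,a_3\geq0$, $p_1,p_2\geq2$ and $q>0$, the energies
\begin{align}\label{eq:example}
W(F)=a_1|F|^{p_1}+a_2|\cof F|^{p_2}+a_3(\det F)^2+(\det F)^{-q}
\end{align}
include compressible neo-Hookean and Mooney--Rivlin materials.
\item \textbf{Isentropic gases.} If $a_1=a_2=a_3=0$, then \eqref{eq:det} is the Lagrangian form of the compressible Euler equations with adiabatic exponent $q+1$.
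\end{itemize}

For strongly elliptic energies, classical solutions of \eqref{eq:det} exist for a short time \cite{HKM}. Small solutions on $\R^3$ are global under a null condition \cite{Si}, but in general singularities form in finite time \cite{Jo}. For polyconvex energies that are finite on all matrices there are global measure-valued solutions \cite{DST}. Weak solutions can be non-unique because of cavitation \cite{PS}. Global existence and uniqueness in dynamic nonlinear elasticity is one of the open problems collected by Ball \cite{Ba}.

A second requirement is that matter does not interpenetrate, that is, $\by(t,\cdot)$ has to stay injective. The energy balance only bounds an integral of $(\det F)^{-q}$. This gives no pointwise lower bound for the Jacobian, and it does not even make the stress integrable. A standard remedy is to add second gradients to the energy. This was done by Healey and Kr\"omer \cite{HK} in statics and, together with viscosity, by Bene\v{s}ov\'a, Kampschulte and Schwarzacher \cite{BKS} in dynamics. We leave the energy as it is, add no dissipation, and perturb the equation by a weak noise instead.

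\subsection{Stochastic elastodynamics}
We let the velocity $\bv=\partial_t\bfeta$ be transported by a random path in $\R^d$, which leads to
\begin{align}\label{eq:sto}
\partial_t\bfeta=\bv,\qquad
\mathrm d\bv=\Div S(\Id+\nabla\bfeta)\dt+\varepsilon\sum_{j=1}^d\partial_j\bv\circ\mathrm dB^{H,j}_t.
\end{align}
Here $\varepsilon\neq0$ and $B^H$ is a $d$-dimensional fractional Brownian motion with Hurst index $H$. The meaning of \eqref{eq:sto} is explained in Section \ref{sec:system}. The noise is linear and conserves momentum and energy along every path. It is essential that it acts on $\bv$ alone. If $\bfeta$ were transported as well, then a translation would remove the noise and every singularity of \eqref{eq:det} would survive.

Brownian transport noise acting on the velocity of an elastic structure was considered by Breit, Mensah and Moyo \cite{BMM} for a linear shell coupled to a fluid. Liu and Luo \cite{LL} studied it for wave equations and obtained a damping term $\Delta\partial_t\bfeta$ in a scaling limit. This damping comes from the It\^o--Stratonovich corrector, and it reflects the fact that the noise makes the Fourier modes of the velocity lose their phase. The loss of phase is much faster at high frequencies when $H$ is small. We use it directly, for a fixed noise and without a scaling limit.

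\subsection{The main result}
For three-dimensional bodies our result reads as follows. The general version is Theorem \ref{thm:main}.

\begin{theorem}\label{thm:intro}
Let $d=3$, let $W$ be given by \eqref{eq:example} with $q>3/2$, and let
\[
\varepsilon\neq0,\qquad 0<H<\frac{2q-3}{6(5q+2)}.
\]
Then, with probability one, \eqref{eq:sto} has a unique global solution for all smooth periodic data with $\det(\Id+\nabla\bfeta_0)>0$. The solution is smooth in space and conserves the energy, and $\by(t,\cdot)$ is a diffeomorphism of $\R^3$ for every $t\geq0$.
\end{theorem}

Uniqueness holds among all distributional solutions, with no entropy condition. The bound on $q$ is sharp up to the endpoint: for $q<d/2$ and small $H$ there are smooth data whose Jacobian reaches zero in finite time, see Theorem \ref{thm:sharp}. We know of no earlier result that gives global classical and injective solutions for large data and a singular energy in several dimensions without viscosity or higher gradients. The noise is indispensable in our argument, and the problem for \eqref{eq:det} itself remains open.

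\subsection{Regularisation by noise: context and method}
Transport noise restores uniqueness for the linear transport equation \cite{FGP}. If it is strong and of high frequency, it prevents blow-up in the Navier--Stokes equations with large probability \cite{FL,Ag}. For quasilinear hyperbolic equations the picture is less favourable. Transport noise gives well-posedness of entropy solutions for scalar conservation laws with rough fluxes \cite{GM}, and noise in the flux improves their regularity \cite{ChGe}. However, shocks still form in the Burgers equation with transport noise \cite{ABT}. Almost sure global regularity for inviscid equations has been obtained with superlinear noise \cite{BMX}, which does not conserve the energy.

Our proof has two steps, and each builds on a known idea.
\begin{itemize}
\item Eliminating the velocity turns \eqref{eq:sto} into a Volterra equation for $F$ with a smoothing kernel. Here we use the notion of an irregular path due to Catellier and Gubinelli \cite{CG}. Such paths were applied to modulated dispersive equations in \cite{ChGu,CGLLO}. The integration by parts in time behind this step is in the spirit of \cite{BIT}.
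\item Bounds on derivatives of the Jacobian, together with a singular energy, give a pointwise lower bound for the Jacobian. This is the observation of \cite{HK}.
\end{itemize}
The two steps do not close by themselves. The smoothing estimate needs a bound for the stress, and the stress is only controlled once the Jacobian is bounded from below. We break this circle by estimating the low frequencies of $F$ through the kinetic energy and using the noise for the high frequencies only. The $C^2$-norm of $F$ is then bounded by a small power of the $L^1$-norm of the stress, see Section \ref{sec:stress}.

\section{Deterministic framework}
\subsection{Conventions}
We equip $\T^d=(\R/2\pi\Z)^d$ with the Lebesgue measure of total mass one and omit $\T^d$ from the notation for function spaces. We write $\widehat f(k)=\int_{\T^d} f(x)e^{-\mathrm ik\cdot x}\dx$ for $k\in\Z^d$, so that $|\widehat f(k)|\leq\|f\|_{L^1}$. Vectors and matrices carry the Euclidean norm, and the divergence of a matrix field is taken row by row. The symbol $\lesssim$ denotes an inequality up to a constant, whose dependencies are stated in each proof.

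\subsection{Stored energies}
Let $\Mp$ be the open set of $d\times d$ matrices with positive determinant. It is exhausted by the compact sets
\[
\mathcal K_R:=\big\{F\in\Mp:\ |F|+(\det F)^{-1}\leq R\big\},
\]
and $\mathcal K_{R-1}$ lies in the interior of $\mathcal K_R$. A \emph{stored energy} is a smooth function $W:\Mp\to[0,\infty)$, and we set $S=DW$. For the global result we assume that there is $c_W>0$ such that
\begin{align}
|S(F)F^\top|&\leq c_W\big(1+W(F)\big),\label{W1}\\
(\det F)^{-q}&\leq c_W\big(1+W(F)\big)\label{W2}
\end{align}
for all $F\in\Mp$. Condition \eqref{W1} says that the energy controls the Kirchhoff stress, and it is taken from \cite{Ba}. For the negative result we instead bound the singularity from above. We then assume that for every $R>0$ there is $c_R>0$ such that
\begin{align}\label{W3}
|S(F)|+(\det F)\,|DS(F)|\leq c_R(\det F)^{-q-1}\qquad\text{for }F\in\Mp,\ |F|\leq R.
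\end{align}
The energies \eqref{eq:example} satisfy \eqref{W1}--\eqref{W3}. To check \eqref{W1}, note that $S(F)F^\top:A$ is the derivative of $W((\Id+sA)F)$ at $s=0$. The derivative of each summand in \eqref{eq:example} is bounded by a multiple of $|A|$ times that summand. We make no assumption of convexity or ellipticity.

We call $(\bfeta_0,\bv_0)$ \emph{admissible data} if
\begin{align}\label{eq:data}
\bfeta_0\in C^3,\qquad \bv_0\in L^2,\qquad \det F_0>0\ \text{ on }\T^d,\quad\text{where }F_0:=\Id+\nabla\bfeta_0.
\end{align}

\subsection{Geometry of the deformation}
The following variant of the argument in \cite{HK} explains the exponent $d/2$.

\begin{lemma}\label{lem:jac}
Let $q>d/2$ and $M\geq1$. If $J\in C^2$ is positive and $\|\nabla^2J\|_{L^\infty}\leq M$, then
\[
\|1/J\|_{L^\infty}\lesssim1+\Big(M^{d/2}\int_{\T^d}J^{-q}\dx\Big)^{\frac2{2q-d}}
\]
with a constant depending only on $d$ and $q$.
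\end{lemma}
\begin{proof}
Let $m=J(x_0)$ be the minimum of $J$. We may assume $m<1$. As $\nabla J(x_0)=0$, Taylor's formula gives $J\leq2m$ on the ball of radius $\sqrt{m/M}<1$ around $x_0$. Hence $m^{-q}(m/M)^{d/2}\lesssim\int J^{-q}\dx$, and we solve for $1/m$.
\end{proof}

In the periodic setting a positive Jacobian implies global injectivity.

\begin{lemma}\label{lem:had}
If $\bfeta\in C^1$ and $\det(\Id+\nabla\bfeta)>0$ on $\T^d$, then $x\mapsto x+\bfeta(x)$ is a diffeomorphism of $\R^d$.
\end{lemma}
\begin{proof}
This is Hadamard's theorem. The map is a local diffeomorphism, and it is proper since $\bfeta$ is bounded. Hence it is a covering of the simply connected space $\R^d$.
\end{proof}

\section{Stochastic framework and the main result}
\subsection{Irregular paths}
Let $w:[0,\infty)\to\R^d$ be continuous with $w_0=0$. We set
\[
\Phi_{s,t}(\xi):=\int_s^te^{\mathrm i\xi\cdot w_r}\dr,\qquad 0\leq s\leq t,\quad \xi\in\R^d.
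\]

\begin{definition}\label{def:irr}
Let $\rho>0$. The path $w$ is \emph{$\rho$-irregular} if for every $T>0$ there is $\Lambda_T<\infty$ such that
\begin{align}\label{eq:irr}
|\Phi_{s,t}(\xi)|\leq\Lambda_T\,(t-s)^{1/2}|\xi|^{-\rho}\qquad\text{for all }0\leq s\leq t\leq T,\ \xi\neq0.
\end{align}
\end{definition}

If $w$ is $\rho$-irregular, then so is $\varepsilon w$ for every $\varepsilon\neq0$. The only probabilistic input in this paper is the following result of Catellier and Gubinelli \cite[Theorem 1.4]{CG}.

\begin{theorem}\label{thm:CG}
Let $B^H$ be a $d$-dimensional fractional Brownian motion with Hurst index $H\in(0,1)$, and let $0<\rho<1/(2H)$ and $T>0$. There is $\beta>1/2$ such that, almost surely,
\[
\sup_{\xi\in\R^d}\ \sup_{0\leq s<t\leq T}\frac{(1+|\xi|)^\rho}{(t-s)^\beta}\bigg|\int_s^te^{\mathrm i\xi\cdot B^H_r}\dr\bigg|<\infty.
\]
\end{theorem}

Taking $T\in\mathbb N$, we see that $B^H$ is almost surely $\rho$-irregular.

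\subsection{The stochastic system}\label{sec:system}
Write $\tau_tf:=f(\cdot+w_t)$. If $w$ is smooth, then $\bv=\tau_t\bu$ solves $\partial_t\bv=\Div S(F)+(\dot w\cdot\nabla)\bv$ if and only if $\partial_t\bu=\tau_t^{-1}\Div S(F)$. The second equation contains no derivative of $w$, and for Brownian motion it is the usual reformulation of the Stratonovich equation. Accordingly, we understand \eqref{eq:sto} as the system
\begin{equation}\label{eq:sys}
\begin{aligned}
\bfeta(t)&=\bfeta_0+\int_0^t\tau_s\bu(s)\ds,\\
\bu(t)&=\bv_0+\int_0^t\tau_s^{-1}\Div S(F(s))\ds
\end{aligned}
\end{equation}
with $w=\varepsilon B^H$. From now on we use the notation
\[
F=\Id+\nabla\bfeta,\qquad J=\det F,\qquad \bv(t)=\tau_t\bu(t).
\]

\begin{definition}[Weak solution]
A \emph{weak solution} on $(0,T)$ is a pair $\bfeta\in L^1(0,T;W^{1,1})$, $\bu\in L^1(0,T;L^1)$ with the following properties:
\begin{itemize}
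\item[(a)] $J>0$ almost everywhere and $S(F)\in L^1(0,T;L^1)$;
\item[(b)] for almost all $t\in(0,T)$, the equations \eqref{eq:sys} hold in the sense of distributions.
\end{itemize}
\end{definition}

\begin{definition}[Regular solution]
A \emph{regular solution} on $[0,T)$ is a solution of \eqref{eq:sys} with $\bfeta\in C([0,T);C^3)$, $\bu\in C^1([0,T);L^2)$ and $J>0$ on $[0,T)\times\T^d$. Its energy is
\[
\mathcal E(t):=\int_{\T^d}\Big(\tfrac12|\bv(t)|^2+W(F(t))\Big)\dx.
\]
\end{definition}

\subsection{The main result}
We can now state the general form of Theorem \ref{thm:intro}.

\begin{theorem}\label{thm:main}
Let $q>d/2$ and let $W$ be a stored energy satisfying \eqref{W1} and \eqref{W2}. Let $w$ be $\rho$-irregular with
\begin{align}\label{eq:rho+}
\rho>\rho_+:=\max\Big\{d+4,\ \frac{d\big((d+2)q+2\big)}{2q-d}\Big\}.
\end{align}
Then the following holds for all admissible data.
\begin{itemize}
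\item[(a)] There is a regular solution on $[0,\infty)$. Its energy is constant, and $x\mapsto x+\bfeta(t,x)$ is a diffeomorphism of $\R^d$ for every $t\geq0$.
\item[(b)] Every weak solution with the same data, on any interval $(0,T)$, agrees with it almost everywhere.
\item[(c)] If the data are smooth, then $\bfeta,\bu\in C^1([0,\infty);C^n)$ for every $n\in\mathbb N$.
\end{itemize}
In particular, if $H<1/(2\rho_+)$, then {\rm(a)--(c)} hold almost surely for $w=\varepsilon B^H$. The exceptional null set does not depend on $\varepsilon\neq0$, on $W$ or on the data, and the solution is adapted to the completed filtration of $B^H$.
\end{theorem}

For $d=3$ we have $\rho_+=3(5q+2)/(2q-3)$, which gives Theorem \ref{thm:intro}. The second result shows that $q\geq d/2$ is necessary. It refers to the maximal regular solution and its lifespan $T^*$, which are constructed in Proposition \ref{prop:max}.

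\begin{theorem}\label{thm:sharp}
Let $0\leq q<d/2$ and let $W$ be a stored energy satisfying \eqref{W3}. Let $w$ be $\rho$-irregular with
\begin{align}\label{eq:rho-}
\rho>\rho_-:=\max\Big\{d+4,\ \frac{d+2}{d-2q}\Big\}.
\end{align}
Consider the data
\[
\bfeta_0=(1-\delta)\bfzeta,\qquad\bv_0=\bfzeta,\qquad\text{where}\quad\bfzeta(x):=-\sin x_1\prod_{j=2}^d\frac{1+\cos x_j}2\ \mathbf e_1 .
\]
They are admissible for $0<\delta<1$. For all sufficiently small $\delta$ we have $T^*\leq2\delta$, the gradient $F$ is bounded in $C^2$ on $[0,T^*)$, and $\min_xJ(t,x)\to0$ as $t\uparrow T^*$. In particular, this holds almost surely for $w=\varepsilon B^H$ if $H<1/(2\rho_-)$, with a random threshold for $\delta$.
\end{theorem}

The local theory is developed in Section \ref{sec:max}. We prove Theorem \ref{thm:main} in Section \ref{sec:global} and Theorem \ref{thm:sharp} in Section \ref{sec:collapse}.

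\begin{remark}
On a bounded time interval, continuous paths which satisfy \eqref{eq:irr} for every $\rho$ are prevalent, and hence dense in the uniform norm \cite{GG}. On that interval, one such path of arbitrarily small amplitude works for all $q>d/2$ at once.
\end{remark}

\begin{remark}
We do not claim that the range of $H$ is optimal, and the proof does not cover Brownian motion. It also leaves open the endpoint $q=d/2$ and bodies with a boundary. The bounds are not uniform as $\varepsilon\to0$.
\end{remark}

\section{Maximal solutions}\label{sec:max}
In this section $W$ is an arbitrary stored energy and $w$ is $\rho$-irregular with $\rho>d+4$.

\subsection{The averaging estimate}
For a vector field $\bff\in L^1$ and a matrix field $G\in L^1(0,T;L^1)$ we define the distribution
\[
\mathscr A[\bff,G](t):=\nabla\int_0^t\tau_s\Big(\bff+\int_0^s\tau_r^{-1}\Div G(r)\dr\Big)\ds.
\]
Inserting the second equation of \eqref{eq:sys} into the first one, we see that every weak solution satisfies
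\begin{align}\label{eq:volterra}
F(t)=F_0+\mathscr A[\bv_0,S(F)](t)\qquad\text{for almost all }t.
\end{align}
Formally $\mathscr A$ loses two derivatives. The oscillations of $w$ more than make up for this.

\begin{lemma}\label{lem:av}
The function $\mathscr A=\mathscr A[\bff,G]$ has mean zero. For $k\neq0$ and $t\leq T$ it satisfies
\begin{align}\label{eq:mode}
|\widehat{\mathscr A}(t,k)|\leq\Lambda_T\,t^{1/2}|k|^{2-\rho}\Big(|\widehat\bff(k)|+\int_0^t|\widehat G(r,k)|\dr\Big).
\end{align}
Moreover, $\mathscr A\in C([0,T];C^2)$ and
\begin{align}\label{eq:av}
\|\mathscr A(t)\|_{C^2}\leq c(d,\rho)\,\Lambda_T\,t^{1/2}\Big(\|\bff\|_{L^1}+\int_0^t\|G(r)\|_{L^1}\dr\Big).
\end{align}
If $\bff\in C^n$ and $G\in C([0,T];C^n)$, then $\mathscr A\in C([0,T];C^{n+2})$.
\end{lemma}
\begin{proof}
The translation $\tau_s$ multiplies the $k$-th Fourier coefficient by $e^{\mathrm ik\cdot w_s}$. By Fubini's theorem,
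\[
\widehat{\mathscr A}(t,k)=\mathrm i\,\Phi_{0,t}(k)\,\widehat\bff(k)\otimes k-\int_0^t\Phi_{r,t}(k)\,e^{-\mathrm ik\cdot w_r}\big(\widehat G(r,k)k\big)\otimes k\dr.
\]
This vanishes for $k=0$, and \eqref{eq:irr} gives \eqref{eq:mode}. Each coefficient is continuous in $t$, and $\sum_{k\neq0}|k|^{4-\rho}<\infty$. So the Fourier series converges in $C^2$, uniformly in $t$, and \eqref{eq:av} follows. Under the additional assumptions, the bracket in \eqref{eq:mode} is $O(|k|^{-n})$, and the series converges in $C^{n+2}$.
\end{proof}

\subsection{Existence and uniqueness}

\begin{proposition}\label{prop:max}
For all admissible data there are $T^*\in(0,\infty]$ and a regular solution on $[0,T^*)$ with the following properties.
\begin{itemize}
\item[(a)] If $T^*<\infty$, then $|F|+1/J$ is unbounded on $[0,T^*)\times\T^d$.
\item[(b)] Every weak solution on $(0,T)$ with the same data agrees with it on $(0,\min\{T,T^*\})$.
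\item[(c)] If the data are smooth, then $\bfeta,\bu\in C^1([0,T^*);C^n)$ for every $n\in\mathbb N$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $R$ be so large that $F_0$ takes values in $\mathcal K_{R-1}$. Choose a smooth, compactly supported function $S_R$ on $\R^{d\times d}$ with $S_R=S$ on $\mathcal K_R$, and consider
\begin{align}\label{eq:trunc}
F^R=F_0+\mathscr A[\bv_0,S_R(F^R)].
\end{align}
By \eqref{eq:av}, for $F_1,F_2\in C([0,T]\times\T^d)$ we have
\[
\big\|\mathscr A[0,S_R(F_1)-S_R(F_2)](t)\big\|_{C^2}\leq c(R,T)\int_0^t\|F_1(r)-F_2(r)\|_{L^\infty}\dr.
\]
So the right-hand side of \eqref{eq:trunc} is a contraction for the norm $\sup_{t\leq T}e^{-\lambda t}\|F(t)\|_{L^\infty}$ if $\lambda$ is large. Hence \eqref{eq:trunc} has a unique continuous solution on every interval $[0,T]$. By Lemma \ref{lem:av}, this solution lies in $C([0,\infty);C^2)$.

Let $T_R>0$ be the supremum of all $t$ such that $F^R$ takes values in $\mathcal K_R$ on $[0,t]\times\T^d$. If $R'>R$, then $F^R$ solves the equation for $F^{R'}$ on $[0,T_R)$. So the two functions agree there, and $T_R\leq T_{R'}$. We set $T^*:=\sup_RT_R$ and $F:=F^R$ on $[0,T_R)$. We then define $\bu$ by the second equation of \eqref{eq:sys} and $\bfeta$ by the first. By \eqref{eq:trunc} we have $\Id+\nabla\bfeta=F$, and we obtain a regular solution.

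(a) Suppose that $T^*<\infty$ and that $F$ takes values in $\mathcal K_{R-1}$ for some $R$. Then $T_R<\infty$, and $F^R(T_R)$ takes values in $\mathcal K_{R-1}$ by continuity. So $F^R$ stays in $\mathcal K_R$ a little longer, which contradicts the definition of $T_R$.

(b) Let $\widetilde F$ be the deformation gradient of a weak solution. By \eqref{eq:volterra} and Lemma \ref{lem:av}, we may assume that $\widetilde F\in C([0,T];C^2)$ and $\widetilde F(0)=F_0$. Fix $t_1<\min\{T,T^*\}$ and choose $R$ such that $F$ takes values in $\mathcal K_{R-1}$ on $[0,t_1]$. Let $t_2\leq t_1$ be maximal such that $\widetilde F$ takes values in $\mathcal K_R$ on $[0,t_2]$. On $[0,t_2]$ both $F$ and $\widetilde F$ solve \eqref{eq:trunc}, so they coincide. In particular, $\widetilde F(t_2)$ takes values in $\mathcal K_{R-1}$, and continuity forces $t_2=t_1$. The remaining unknowns are determined by $F$ through \eqref{eq:sys}.

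(c) If $F\in C([0,T^*);C^n)$, then $S(F)$ belongs to the same space. Lemma \ref{lem:av} and \eqref{eq:volterra} then give $F\in C([0,T^*);C^{n+2})$. By induction, $F$ is continuous with values in every $C^n$. The claim now follows from \eqref{eq:sys}.
\end{proof}

\subsection{The energy balance}

\begin{lemma}\label{lem:energy}
The energy of a regular solution is constant.
\end{lemma}
\begin{proof}
Translations are isometries of $L^2$ and act strongly continuously on it. Hence $\bv$ is continuous with values in $L^2$, and
\[
\frac{\mathrm d}{\mathrm dt}\int_{\T^d}\tfrac12|\bv|^2\dx=\frac{\mathrm d}{\mathrm dt}\int_{\T^d}\tfrac12|\bu|^2\dx=\int_{\T^d}\bv\cdot\Div S(F)\dx.
\]
Fix $s$. For $t$ close to $s$, the function
\[
G_{s,t}:=\int_0^1S\big(F(s)+\theta(F(t)-F(s))\big)\dd\theta
\]
is well defined, and it converges to $S(F(s))$ in $C^1$ as $t\to s$. Since $\bfeta(t)-\bfeta(s)=\int_s^t\bv\dr$, an integration by parts gives
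\[
\int_{\T^d}\big(W(F(t))-W(F(s))\big)\dx=\int_{\T^d}G_{s,t}:\nabla\big(\bfeta(t)-\bfeta(s)\big)\dx=-\int_s^t\!\!\int_{\T^d}\bv(r)\cdot\Div G_{s,t}\dx\dr.
\]
We divide by $t-s$ and let $t\to s$. The result cancels the derivative of the kinetic energy.
\end{proof}

\section{Global solutions}\label{sec:global}
We now assume the hypotheses of Theorem \ref{thm:main} and consider the solution from Proposition \ref{prop:max}.

\subsection{Control of the stress}\label{sec:stress}

\begin{proposition}\label{prop:bound}
For every $T>0$ we have
\begin{align}\label{eq:bound}
\sup_{0\leq t<\min\{T,T^*\}}\Big(\|F(t)\|_{C^2}+\|1/J(t)\|_{L^\infty}\Big)\leq c,
\end{align}
where $c$ depends only on $d$, $q$, $\rho$, $c_W$, $T$, $\Lambda_T$ and on upper bounds for $\mathcal E(0)$ and $\|F_0\|_{C^2}$.
\end{proposition}
\begin{proof}
All implicit constants depend only on the quantities listed. Fix $T_1<\min\{T,T^*\}$ and set
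\[
\Sigma:=1+\sup_{t\leq T_1}\|S(F(t))\|_{L^1}<\infty,\qquad a:=1+\frac d2.
\]
By Lemma \ref{lem:energy} and \eqref{W2}, for $t\leq T_1$ we have
\begin{align}\label{eq:en}
\|\bv(t)\|_{L^2}+\int_{\T^d}W(F(t))\dx+\int_{\T^d}J(t)^{-q}\dx\lesssim1.
\end{align}

\emph{Step 1: derivatives of $F$.} Let $N\geq1$, $n\in\{0,1,2\}$ and $t\leq T_1$. For the low frequencies we use $F(t)-F_0=\nabla\int_0^t\bv\ds$, the Cauchy--Schwarz inequality and \eqref{eq:en}. This yields
\[
\sum_{|k|\leq N}|k|^n\big|\widehat F(t,k)-\widehat F_0(k)\big|
\leq\int_0^t\sum_{|k|\leq N}|k|^{n+1}|\widehat\bv(s,k)|\ds\lesssim N^{n+a}.
\]
For the high frequencies we use \eqref{eq:volterra} and \eqref{eq:mode}. As $\rho>d+4$ and $2a=d+2$, we get
\[
\sum_{|k|>N}|k|^n\big|\widehat F(t,k)-\widehat F_0(k)\big|
\lesssim\Sigma\sum_{|k|>N}|k|^{n+2-\rho}\lesssim\Sigma\,N^{n+2a-\rho}.
\]
The choice
\begin{align}\label{eq:N}
N:=\Sigma^{\frac1{\rho-a}}\geq1
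\end{align}
makes the two bounds equal. Therefore
\begin{align}\label{eq:FN}
\|\nabla^nF(t)\|_{L^\infty}\lesssim N^{n+a},\qquad n=0,1,2.
\end{align}

\emph{Step 2: the Jacobian.} The determinant is a homogeneous polynomial of degree $d$. So each second derivative of $J$ is a sum of products of $d$ entries of $F$ which carry two derivatives in total. By \eqref{eq:FN}, it follows that $\|\nabla^2J(t)\|_{L^\infty}\lesssim N^{ad+2}$. Lemma \ref{lem:jac} and \eqref{eq:en} now give
\begin{align}\label{eq:JN}
\|1/J(t)\|_{L^\infty}\lesssim N^b,\qquad b:=\frac{d(ad+2)}{2q-d}.
\end{align}

\emph{Step 3: the stress.} We write $S(F)=\big(S(F)F^\top\big)F^{-\top}$ and use $|F^{-1}|\lesssim|F|^{d-1}/J$. From \eqref{W1}, \eqref{eq:en}, \eqref{eq:FN} and \eqref{eq:JN} we obtain
\[
\|S(F(t))\|_{L^1}\lesssim\|F^{-1}(t)\|_{L^\infty}\int_{\T^d}\big(1+W(F(t))\big)\dx\lesssim N^{a(d-1)+b}.
\]
We take the supremum over $t\leq T_1$ and recall \eqref{eq:N}. This gives
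\[
N^{\rho-a}=\Sigma\lesssim N^{a(d-1)+b},\qquad\text{that is,}\qquad N^{\rho-(ad+b)}\lesssim1.
\]
Now
\[
ad+b=\frac{2qad+2d}{2q-d}=\frac{d\big((d+2)q+2\big)}{2q-d}<\rho
\]
by \eqref{eq:rho+}. Hence $N\lesssim1$, with a constant that does not depend on $T_1$. Inserting this into \eqref{eq:FN} and \eqref{eq:JN} proves \eqref{eq:bound}.
\end{proof}

\subsection{No interpenetration}
If $T^*$ were finite, then \eqref{eq:bound} with $T=T^*$ would contradict Proposition \ref{prop:max}(a). So $T^*=\infty$. The energy is constant by Lemma \ref{lem:energy}. Since $J>0$ everywhere, Lemma \ref{lem:had} shows that the deformation is a diffeomorphism at all times. This proves part (a) of Theorem \ref{thm:main}. Parts (b) and (c) are contained in Proposition \ref{prop:max}.

Finally, let $H<1/(2\rho_+)$ and fix $\rho\in(\rho_+,1/(2H))$. By Theorem \ref{thm:CG}, the path $B^H$ is $\rho$-irregular on an event of probability one. On this event the deterministic statement applies to $w=\varepsilon B^H$, for all $\varepsilon\neq0$, all $W$ satisfying \eqref{W1} and \eqref{W2}, and all admissible data. The Fourier coefficients of the Picard iterates for \eqref{eq:trunc} at time $t$ are measurable functions of $w|_{[0,t]}$. The same is then true for $F^R(t)$ and for $F(t)=\lim_{R\to\infty}F^R(t)$. By \eqref{eq:sys}, the solution is adapted. The proof of Theorem \ref{thm:main} is complete.\qed

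\section{Collapse below the critical exponent}\label{sec:collapse}
We turn to Theorem \ref{thm:sharp}. The body starts close to a state of finite energy whose Jacobian vanishes at one point, and it moves towards that state. We show that the stress is too weak to stop it. Implicit constants may depend on $d,q,\rho,W$ and $\Lambda_1$, but not on $\delta$.

\subsection{The limiting deformation}
Set
\[
\psi(x):=\cos x_1\prod_{j=2}^d\frac{1+\cos x_j}2,\qquad F_*:=\Id+\nabla\bfzeta.
\]
Only the first component of $\bfzeta$ is non-zero, so $\det(\Id+s\nabla\bfzeta)=1-s\psi$ for all $s\in\R$. In particular,
\[
\det F_*=1-\psi,\qquad\cof F_*:\nabla\bfzeta=-\psi.
\]
The function $\psi$ attains its maximum $1$ only at the origin, and $-\nabla^2\psi(0)=\operatorname{diag}(1,\frac12,\dots,\frac12)$. Thus $\det F_0=1-(1-\delta)\psi$ has the minimum $\delta$ at the origin, and the data are admissible.

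By continuity there are an open ball $B$ around the origin of radius less than one, and numbers $\epsilon_0,c_0>0$, with the following property. Whenever
\begin{align}\label{eq:boot}
\|F-F_*\|_{C^2}+\|\bv-\bfzeta\|_{C^1}\leq\epsilon_0,
\end{align}
we have
\begin{align}\label{eq:cons}
J\geq c_0\ \text{ on }\T^d\setminus B,\qquad\nabla^2J\geq\tfrac18\Id\ \text{ on }\overline B,\qquad\cof F:\nabla\bv\leq-\tfrac12\ \text{ on }\overline B.
\end{align}

Let $(\bfeta,\bu)$ be the maximal solution, which is smooth in space by Proposition \ref{prop:max}(c). We take $\delta<1/2$ so small that \eqref{eq:boot} holds with strict inequality at $t=0$. Let $T_1\in(0,T^*]$ be the supremum of all $t<T^*$ such that \eqref{eq:boot} holds on $[0,t]$. Since $\partial_tJ=\cof F:\nabla\bv$, we have $0<J(t,0)\leq\delta-t/2$ for $t<T_1$. Hence
\begin{align}\label{eq:T1}
T_1\leq2\delta<1.
\end{align}

\subsection{Integrability of the stress}
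By \eqref{eq:rho-} we can fix $\sigma$ and $\kappa$ with
\[
\frac{d+2}{2\rho}<\sigma<\kappa<\min\Big\{\frac12,\ \frac d2-q\Big\}.
\]
Let $0\leq r<t<T_1$, and let $x_t$ minimise $J(t,\cdot)$ over the convex set $\overline B$. Then $\nabla J(t,x_t)\cdot(x-x_t)\geq0$ for all $x\in\overline B$. Using \eqref{eq:cons} and $J(t,x_t)>0$, we find that for $x\in\overline B$
\[
J(r,x)\geq J(t,x)+\tfrac12(t-r)\geq\tfrac1{16}\big(t-r+|x-x_t|^2\big).
\]
Consequently, for $j=1,2$ and $x\in\overline B$,
\[
J(r,x)^{-q-j}\lesssim(t-r)^{\kappa-j}\,|x-x_t|^{-2(q+\kappa)}.
\]
The last factor is integrable over $B$, uniformly in $x_t$, because $2(q+\kappa)<d$. Outside $B$ we have $J\geq c_0$. Moreover, $F$ and $\partial_tF=\nabla\bv$ are bounded by \eqref{eq:boot}. Writing $G:=S(F)$, we therefore deduce from \eqref{W3} that
\begin{align}\label{eq:G}
\|G(r)\|_{L^1}\lesssim(t-r)^{\kappa-1},\qquad\|\partial_rG(r)\|_{L^1}\lesssim(t-r)^{\kappa-2}.
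\end{align}

\subsection{Loss of invertibility}
We now improve \eqref{eq:boot} for $t<T_1$. By \eqref{eq:volterra}, \eqref{eq:av}, \eqref{eq:T1} and \eqref{eq:G},
\begin{align}\label{eq:Fimp}
\|F(t)-F_*\|_{C^2}\lesssim\delta+t^{1/2}(1+t^\kappa)\lesssim\delta^{1/2}.
\end{align}
For the velocity we interpolate \eqref{eq:irr} with the trivial bound $|\Phi_{r,t}|\leq t-r$. Since $2\sigma<1$, this gives
\[
|\Phi_{r,t}(k)|\leq\Lambda_1^{2\sigma}(t-r)^{1-\sigma}|k|^{-2\sigma\rho},\qquad k\neq0.
\]
As $e^{-\mathrm ik\cdot w_r}=-\partial_r\overline{\Phi_{r,t}(k)}$, an integration by parts in the second equation of \eqref{eq:sys} yields
\[
\widehat\bu(t,k)-\widehat\bfzeta(k)=\mathrm i\,\overline{\Phi_{0,t}(k)}\,\widehat G(0,k)k+\mathrm i\int_0^t\overline{\Phi_{r,t}(k)}\,\partial_r\widehat G(r,k)k\dr.
\]
We insert \eqref{eq:G} and use $2\sigma\rho>d+2$ and $\kappa>\sigma$ to obtain
\[
\|\bu(t)-\bfzeta\|_{C^1}\lesssim\sum_{k\neq0}|k|^{2-2\sigma\rho}\Big(t^{\kappa-\sigma}+\int_0^t(t-r)^{\kappa-\sigma-1}\dr\Big)\lesssim\delta^{\kappa-\sigma}.
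\]
Since $\bv=\tau_t\bu$, it follows that
\begin{align}\label{eq:vimp}
\|\bv(t)-\bfzeta\|_{C^1}\leq\|\bu(t)-\bfzeta\|_{C^1}+\|\tau_t\bfzeta-\bfzeta\|_{C^1}\lesssim\delta^{\kappa-\sigma}+\sup_{s\leq2\delta}|w_s|.
\end{align}

The right-hand sides of \eqref{eq:Fimp} and \eqref{eq:vimp} tend to zero as $\delta\to0$. So, for small $\delta$, the bound \eqref{eq:boot} holds on $[0,T_1)$ with $\epsilon_0/2$ in place of $\epsilon_0$. By continuity this forces $T_1=T^*$. Hence $T^*\leq2\delta$, and $F$ is bounded in $C^2$ on $[0,T^*)$. By Proposition \ref{prop:max}(a), the Jacobian is not bounded away from zero. It is at least $c_0$ outside $B$ and decreasing in time on $\overline B$. Therefore $\min_xJ(t,x)\to0$ as $t\uparrow T^*$. The assertion on fractional Brownian motion follows from Theorem \ref{thm:CG}, and Theorem \ref{thm:sharp} is proved.\qed

\end{document}
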